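\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\def\bfk{\mathbf{k}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\C{\mathbf{C}}
\def\A{\mathbb{A}}
\def\X{\mathbf{X}}
\def\T{\mathcal{T}}
\def\Aut{{\sf Aut}}
\def\Tame{{\sf Tame}}
\def\GL{{\sf GL}}
\def\Cr{{\mathrm{Cr}}}
\def\Jac{{\mathrm{Jac}}}
\def\dist{{\sf dist}}

\begin{document}

\title{Distortion in tame automorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distorted elements of the tame automorphism group of affine three-space over an algebraically closed field of characteristic zero. An element of infinite order is distorted if and only if it is triangularizable and its Jacobian is a root of unity. In particular, the linear map $(2x,y/2,z)$ is distorted. In every dimension $n\geq 3$, the distortion of such triangular maps exceeds every polynomial, and in positive characteristic it is exactly exponential.
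\end{abstract}

\maketitle

\section{Introduction}

Let $\bfk$ be an algebraically closed field. Cantat and Cornulier \cite{CC} asked for a description of the distorted elements in groups of birational transformations, and obtained one for the plane Cremona group. We solve this problem for the group of tame automorphisms of $\A^3_\bfk$ in characteristic zero. The proof combines: (1) a family of relations that raise a diagonal map to an arbitrary power while using it only a bounded number of times; (2) the CAT(0) space of Lamy and Przytycki; (3) a projection from a horosphere of that space to a tree.

\subsection{Distortion}

Let $G$ be a group and $S\subset G$ a finite symmetric set containing $1$. We write $|g|$ for the word length with respect to $S$, with $|g|=\infty$ if $g\notin\langle S\rangle$. For $f\in \langle S\rangle$ of infinite order, set
\[
\delta_{f,S}(m)=\sup\{N\,;\ |f^N|\leq m\}.
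\]
We say that $f$ is {\bf distorted} in $G$ if $|f^N|/N\to 0$ for some $S$. As in \cite{CC}, the distortion is {\bf at least} $\phi$ if $\phi\preceq\delta_{f,S}$ for some $S$, and {\bf at most} $\phi$ if $\delta_{f,S}\preceq \phi$ for every $S$. Here $\phi\preceq\psi$ means that $\phi(m)\leq C\psi(Cm)+C$ for some constant $C$.

\subsection{Distortion in tame groups}

An automorphism of $\A^n_\bfk$ is {\bf triangular} if it has the form
\begin{equation}\label{eq:tri}
f=\big(a_1x_1+P_1(x_2,\dots,x_n),\ a_2x_2+P_2(x_3,\dots,x_n),\ \dots,\ a_nx_n+P_n\big).
\end{equation}
Its Jacobian is $\Jac(f)=a_1\cdots a_n$. The affine and triangular maps generate the {\bf tame group} $\Tame_n(\bfk)\subset\Aut(\A^n_\bfk)$.

\begin{thm}\label{main}
Let $\bfk$ be algebraically closed of characteristic $0$. An element $f\in\Tame_3(\bfk)$ of infinite order is distorted in $\Tame_3(\bfk)$ if and only if
\begin{itemize}
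\item $f$ is conjugate in $\Tame_3(\bfk)$ to a triangular automorphism, and
\item $\Jac(f)$ is a root of unity.
\end{itemize}
\end{thm}

These conditions are sufficient in all dimensions $n\geq3$, in the following quantitative form.

\begin{thm}\label{rates}
Let $\bfk$ be algebraically closed and $n\geq 3$. Let $f$ be a triangular automorphism \eqref{eq:tri} of infinite order whose Jacobian is a root of unity. For some $c>0$, its distortion in $\Tame_n(\bfk)$, and in $\Aut(\A^n_\bfk)$, is
\begin{enumerate}
\item exactly exponential, if $\bfk$ has positive characteristic;
\item at least $m^{c\log m}$ and at most exponential, if $\bfk$ has characteristic $0$ and some $a_i$ is not a root of unity;
\item at least $\exp(m^{c\log m})$ and at most doubly exponential, if $\bfk$ has characteristic $0$ and all the $a_i$ are roots of unity.
\end{enumerate}
\end{thm}

In the Cremona group, diagonal maps are distorted because monomial transformations normalize the diagonal torus. This mechanism is absent from $\Aut(\A^n_\bfk)$, since $\A^n_\bfk$ has no non-constant invertible function. To our knowledge, no distorted element of $\Aut(\A^n_\bfk)$ was known apart from virtually unipotent ones.

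Theorem~\ref{main} does not extend to all dimensions. The map
\begin{equation}\label{eq:g}
g(t,a,b)=(t,\,-b,\,a+tb)
\end{equation}
has linear degree growth, so it is undistorted in $\Tame_3(\bfk)$. We show in \S\ref{par:seven} that it becomes distorted in $\Tame_7(\bfk)$.

Our results fall short of the general problem in two respects. We do not classify the distorted elements of $\Aut(\A^3_\bfk)$ or of $\Cr_3(\bfk)$, and our bounds do not match in characteristic $0$. For $\Cr_3$ there is a serious obstacle: in \S\ref{par:VP} we exhibit a plane Jonqui\`eres twist whose non-distortion in $\Cr_3(\Q)$ would separate the constant-free versions of Valiant's classes VP and VNP.

\begin{que}
Is the distortion of $(2x,y/2,z)$ in $\Tame_3(\C)$ subexponential?
\end{que}

\subsection{Earlier work}

In dimension $2$, non-distortion theorems are due to Cantat and Cornulier \cite{CC} and to Blanc and Furter \cite{BF}. Lonjou and Urech \cite{LU} proved that, in any dimension, a distorted birational map is conjugate to an automorphism of some variety. This puts no restriction on polynomial automorphisms.

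The idea of measuring paths that avoid a horoball is taken from \cite{CC}, and Section~\ref{par:upper} is an elementary case of their height estimate. The space of Section~\ref{par:space} is that of Lamy and Przytycki \cite{LP2}. They study its parabolic isometries in \cite{LP3}, and the tree of \S\ref{par:tree} is closely related to the vertex links of \cite{LP1}. Their CAT(0) theorem and our argument both depend on the work of Shestakov and Umirbaev \cite{SU}.

Evaluating a formula by commutators of shears is the method of Ben-Or and Cleve \cite{BC}. Computing a power with a bounded number of accesses to the input is a theme of catalytic computation \cite{BCKLS,AFMSV,Vi}. Those programs use a number of registers that grows with the exponent. Lemma~\ref{lem:key} uses three, because its input is a unit.

\section{Degrees, Jacobians and upper bounds}\label{par:upper}

Let $S\subset\Aut(\A^n_\bfk)$ be finite and symmetric, and let $K$ be the field generated by the coefficients of its elements. If $a\in K^\times$ is not a root of unity, then $K$ has an absolute value $|\cdot|_v$ with $|a|_v\neq 1$ (see \cite[Lemma 4.1]{Ti}).

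\begin{lem}\label{lem:nec}
If $f\in\Aut(\A^n_\bfk)$ is distorted, then $\Jac(f)$ is a root of unity and $\deg(f^N)^{1/N}\to 1$.
\end{lem}

\begin{proof}
The functions $\log\deg(\cdot)$ and $\big|\log|\Jac(\cdot)|_v\big|$ are subadditive on $\langle S\rangle$. They are therefore bounded by a multiple of the word length.
\end{proof}

\begin{pro}\label{pro:upper}
The upper bounds in Theorem~\ref{rates} hold.
\end{pro}

\begin{proof}
Fix an absolute value on $K$. For a polynomial $P$, let $\|P\|$ be the sum of the absolute values of its coefficients. For $h=(h_1,\dots,h_n)$, set $\|h\|=\max(2,\|h_1\|,\dots,\|h_n\|)$. Then $\|s\circ h\|\leq\|s\|\,\|h\|^{\deg s}$. By induction, $\log\|h\|\leq C^{|h|}$ for some constant $C$.

Suppose that some $a_i$ is not a root of unity. This is automatic in positive characteristic, where triangular maps with $a_1=\dots=a_n=1$ have finite order. Replacing $f$ by $f^{-1}$ if necessary, we can choose the absolute value so that $|a_i|_v>1$. Since $a_i^N$ is a coefficient of $f^N$, we get $N\log|a_i|_v\leq C^{|f^N|}$.

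Otherwise, $K$ embeds in $\C$, and some power $f^r\neq \mathrm{id}$ has components $x_i+Q_i(x_{i+1},\dots,x_n)$. Let $i$ be the largest index with $Q_i\neq0$. The $i$-th component of $f^{rN}$ is $x_i+NQ_i$, so $\log(N\|Q_i\|)\leq C^{r|f^N|}$.
\end{proof}

\section{Distortion of triangular automorphisms}\label{par:lower}

\subsection{Shears and formulas}

Let $R$ be a commutative ring, and let $x,y,z$ be the coordinates of $\A^3_R$. If $P$ does not involve $y$, we write $e_y(P)=(x,y+P,z)$, and we define $e_x(P)$ and $e_z(P)$ similarly. For $a\in R^\times$, set
\[
\Delta(a)=(ax,\,a^{-1}y,\,z).
\]
In this section, $S$ is a finite symmetric set containing the permutations of the coordinates and the maps
\[
e_z(1),\quad e_z(x),\quad e_y(xz),\quad \rho=(-y,x,z),\quad \tau=(1-x,y,z).
\]
When $2\in R^\times$, we also require $e_y(z^2/4)\in S$. For $Q\in R[x]$ we set
\[
\ell(Q)=|e_z(Q)|.
\]
Thus $\ell(P\pm Q)\leq\ell(P)+\ell(Q)$, and conjugation by $\tau$ gives
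\begin{equation}\label{eq:tau}
\ell(Q(1-x))\leq\ell(Q)+2.
\end{equation}
For $P,Q\in R[x]$, a direct computation gives
\begin{equation}\label{eq:comm}
e_y(PQ)=e_z(-Q)\circ e_y(Pz)\circ e_z(Q)\circ e_y(-Pz).
\end{equation}

\begin{lem}\label{lem:whitehead}
For every $b\in R^\times$, we have $|\Delta(b)|\leq 4\ell(b)+2\ell(b^{-1})+11$.
\end{lem}

\begin{proof}
Equation~\eqref{eq:comm} with $P=x$ shows that $|e_y(b^{\pm1}x)|\leq2\ell(b^{\pm1})+2$. Exchanging $x$ and $y$, we get $|e_x(by)|\leq 2\ell(b)+4$. Finally,
\[
\Delta(b)=e_x(by)\circ e_y(-b^{-1}x)\circ e_x(by)\circ\rho.\qedhere
\]
\end{proof}

A {\bf formula} is an expression built from given inputs with the binary operations $+$, $-$ and $\times$. Its {\bf depth} is the height of the corresponding tree.

\begin{lem}\label{lem:formula}
Assume $2\in R^\times$. If $Q\in R[x]$ is the value of a formula of depth $h$ whose inputs satisfy $\ell\leq L$, with $L\geq1$, then $\ell(Q)\leq 16^hL$.
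\end{lem}

\begin{proof}
Since $(z+P)^2-(z-P)^2=4Pz$, we have
\[
e_y(Pz)=e_z(-P)\circ e_y(z^2/4)\circ e_z(2P)\circ e_y(-z^2/4)\circ e_z(-P).
\]
So $|e_y(Pz)|\leq4\ell(P)+2$. Insert this in \eqref{eq:comm} and exchange $y$ and $z$:
\[
\ell(PQ)\leq 8\ell(P)+2\ell(Q)+6\leq 16\max(\ell(P),\ell(Q),1).
\]
The lemma follows by induction on $h$.
\end{proof}

\subsection{Diagonal automorphisms}

The point of the next lemma is that the coefficient of $|\Delta(a)|$ does not depend on $D$.

\begin{lem}\label{lem:key}
There is an absolute constant $C\geq1$ such that, if $2\in R^\times$, then
\[
|\Delta(a^D)|\leq C\,|\Delta(a)|+D^C
\]
for every $a\in R^\times$ and every integer $D\geq2$.
\end{lem}

\begin{proof}
Expanding $(x+(1-x))^{2D-1}$ gives the B\'ezout relation
\begin{equation}\label{eq:bezout}
1=x^DA_D(x)+(1-x)^DA_D(1-x),
\end{equation}
where
\[
A_D(x)=\sum_{j=0}^{D-1}\binom{2D-1}{j}x^{D-1-j}(1-x)^j.
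\]
Each binomial coefficient is less than $4^D$. It is therefore a sum of at most $2D$ powers of $2$, each of which is a product of at most $2D$ factors $1+1$. Computing sums and products along balanced trees, we obtain formulas of depth $O(\log D)$ for $x^D$ and $A_D$, with inputs $1$ and $x$. By Lemma~\ref{lem:formula}, $\ell(x^D)$ and $\ell(A_D)$ are at most $D^{C_0}$ for an absolute constant $C_0$.

Now $\Delta(a)^{-1}\circ e_z(x^D)\circ\Delta(a)=e_z(a^Dx^D)$. Hence the polynomial $Q=a^Dx^DA_D$ satisfies
\[
\ell(Q)\leq16\,\big(2|\Delta(a)|+D^{C_0}\big).
\]
By \eqref{eq:bezout}, $Q(x)+Q(1-x)$ is the constant $a^D$. So \eqref{eq:tau} gives
\[
\ell(a^D)\leq 64|\Delta(a)|+32D^{C_0}+2.
\]
The same bound holds for $\ell(a^{-D})$, and Lemma~\ref{lem:whitehead} concludes the proof.
\end{proof}

\begin{pro}\label{pro:diag0}
Assume $2\in R^\times$ and $\Delta(a)\in S$. There is a constant $C'$ such that $|\Delta(a)^N|\leq\exp(C'\sqrt{\log N})$ for all $N\geq2$.
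\end{pro}

\begin{proof}
Set $T(N)=\max_{0\leq j\leq N}|\Delta(a^j)|$. Euclidean division by $D$ and Lemma~\ref{lem:key} give
\[
T(DN)\leq C\,T(N)+D^C+D\leq C\,T(N)+D^{C+1}.
\]
Let $N_i=2^{i(i+1)/2}$, so that $N_i=2^iN_{i-1}$. Then $T(N_0)\leq 1$ and
\[
T(N_i)\leq C\,T(N_{i-1})+2^{(C+1)i}.
\]
By induction, $T(N_i)\leq 2^{(C+2)i}$. Take $i=\lceil\sqrt{2\log_2N}\rceil$.
\end{proof}

In positive characteristic, the Frobenius map gives a better estimate. The argument is modelled on the distortion of unipotent matrices in \cite{LMR}.

\begin{pro}\label{pro:diagp}
Assume that $R$ has prime characteristic $p$, and let $a\in R^\times$. For a suitable set $S$ of tame automorphisms, $|\Delta(a)^{p^r}|=O(r)$.
\end{pro}

\begin{proof}
Let $t_v$ be the translation by $v\in R^3$. Add to $S$ the map $\Phi=(x^p+y,x,z)$, the translations by $(a^{\pm1},0,0)$, and their inverses. Since $\Phi$ is additive, $\Phi\circ t_v\circ\Phi^{-1}=t_{\Phi(v)}$.

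The first coordinate of $\Phi^j(x,0,0)$ is a monic additive polynomial $U_j(x)$ of degree $p^j$ over the prime field. So $x^{p^r}=\sum_{j\leq r}n_jU_j(x)$ for some integers $0\leq n_j<p$. With $v=(a,0,0)$, the word
\[
t=t_v^{n_0}\circ\Phi\circ t_v^{n_1}\circ\Phi\circ\cdots\circ\Phi\circ t_v^{n_r}\circ\Phi^{-r}
\]
has length $O(r)$. It is the translation by $\sum_j n_j\Phi^j(v)$, a vector with first coordinate $a^{p^r}$. Therefore
\[
t^{-1}\circ e_z(x)\circ t\circ e_z(-x)=e_z(a^{p^r}),
\]
and $\ell(a^{p^r})=O(r)$. The same holds for $a^{-1}$, so Lemma~\ref{lem:whitehead} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{rates}}

By Proposition~\ref{pro:upper}, only the lower bounds remain. To prove them we may replace $f$ by a power or by a tame conjugate. So we assume $\Jac(f)=1$, and in case (3) we assume that all the $a_i$ are equal to $1$.

Choose positive integer weights for the variables so that the weighted degree of each $P_i$ is at most the weight of $x_i$. The triangular maps with this property form a connected solvable algebraic group, in which the diagonal maps form a maximal torus. Every semisimple element is conjugate into that torus \cite[Theorem 10.6]{Bo}. By the Jordan decomposition, we may thus assume that $f=s\circ u=u\circ s$, where $s=(a_1x_1,\dots,a_nx_n)$ and $u$ is unipotent and triangular.

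\subsubsection{The semisimple part}
Let $\Delta_{ij}(a)$ multiply $x_i$ by $a$ and $x_j$ by $a^{-1}$. Since $n\geq3$, Propositions~\ref{pro:diag0} and~\ref{pro:diagp} apply to these maps. Moreover, $s$ is the product of the commuting maps $\Delta_{in}(a_i)$, $i<n$.

In characteristic $p$, the element $u$ has finite order. So $|f^{p^r}|=O(r)$, which proves (1). In characteristic $0$ we get
\begin{equation}\label{eq:s}
|s^{2^r}|\leq\exp(O(\sqrt r)).
\end{equation}

\subsubsection{The unipotent part}
Assume that $\bfk$ has characteristic $0$. The components of $u^N$ have the form $x_i+Q_i(N,x_{i+1},\dots,x_n)$, with $Q_i$ polynomial in all its arguments. Hence $u^N$ is a product of a fixed number of shears $e_{x_i}(N^dM)$. Here the exponents $d$ and the terms $M$ do not depend on $N$, and each $M$ is a scalar multiple of a monomial that does not involve $x_i$.

Consider one such shear. Choose $j\neq i$ and set $w=1+\deg_{x_j}M$. Then
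\[
\Delta_{ij}(2)^q\circ e_{x_i}(M)\circ\Delta_{ij}(2)^{-q}=e_{x_i}(2^{wq}M).
\]
For $N=2^r$, write $rd=wq+q'$ with $0\leq q'<w$. The shear $e_{x_i}(N^dM)$ is the conjugate of $e_{x_i}(M)^{2^{q'}}$ by $\Delta_{ij}(2)^q$. After enlarging $S$, Proposition~\ref{pro:diag0} gives
\begin{equation}\label{eq:u}
|u^{2^r}|\leq\exp(O(\sqrt{\log r})).
\end{equation}

By \eqref{eq:s} and \eqref{eq:u}, there is $c>0$ such that $|f^{2^r}|\leq m$ when $m$ is large and $r\leq c(\log m)^2$. This proves (2). In case (3) we have $f=u$, and the same inequality holds for $r\leq\exp(c(\log m)^2)$. This proves (3). \qed

\section{The space of weighted degrees}\label{par:space}

From now on, $\bfk$ is algebraically closed of characteristic $0$.

\subsection{The Lamy--Przytycki space}

A {\bf frame} is the triple $u=(u_1,u_2,u_3)$ of components of a tame automorphism of $\A^3_\bfk$. Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be a triple of positive real numbers with $\alpha_1\alpha_2\alpha_3=1$. For $P\in\bfk[x,y,z]$, let $\nu_{u,\alpha}(P)$ be the weighted degree of $P$ as a polynomial in $u_1,u_2,u_3$, where $u_i$ has weight $\alpha_i$.

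Let $\X$ be the set of all the functions $\nu_{u,\alpha}$, and let $o\in\X$ be the usual degree. The group $\Tame_3(\bfk)$ acts on $\X$ by $(h\nu)(P)=\nu(P\circ h)$.

For a fixed frame $u$, the functions $\nu_{u,\alpha}$ form an {\bf apartment}. We identify it, through $\beta=\log\alpha$, with the Euclidean plane $\beta_1+\beta_2+\beta_3=0$. Let $\dist(\nu,\nu')$ be the infimum of the total lengths of the finite chains of segments from $\nu$ to $\nu'$, each segment lying in an apartment. The action preserves $\dist$.

\begin{thm}[Lamy and Przytycki \cite{LP2}]
The space $(\X,\dist)$ is a complete {\rm CAT(0)} metric space.
\end{thm}

In \cite{LP2}, the points of $\X$ are described as the valuations $-\nu_{u,\alpha}$ up to scaling.

The graded algebra associated to $\nu=\nu_{u,\alpha}$ has Hilbert series $\prod_i(1-q^{\alpha_i})^{-1}$. So $\nu$ determines its weights up to order. We denote them by $\alpha_1(\nu)\geq\alpha_2(\nu)\geq\alpha_3(\nu)$. A frame $u$ is {\bf adapted} to $\nu$ if $\nu=\nu_{u,\alpha}$ with the weights in this order. In an adapted frame,
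\begin{equation}\label{eq:small}
\nu(P)<\alpha_1\ \Rightarrow\ P\in\bfk[u_2,u_3],\qquad \nu(P)<\alpha_2\ \Rightarrow\ P\in\bfk[u_3].
\end{equation}

Set $\kappa=\sqrt{2/3}<1$.

\begin{lem}\label{lem:lip}
The functions $\nu\mapsto\log\alpha_i(\nu)$, and the functions $\nu\mapsto\log\nu(P)$ for non-constant $P$, are $\kappa$-Lipschitz on $\X$.
\end{lem}

\begin{proof}
It suffices to check this on an apartment. There, $\log\nu(P)$ is a maximum of functions $\log\sum_i n_ie^{\beta_i}$, with integers $n_i\geq0$ that are not all zero. The gradient of such a function is a probability vector $p$. Its projection to the plane $\sum\beta_i=0$ has squared norm $\|p\|^2-1/3\leq2/3$. In particular the coordinates $\beta_i$ are $\kappa$-Lipschitz, and so are their decreasing rearrangements.
\end{proof}

\subsection{Invariant subalgebras}

We say that $f$ {\bf preserves} a subset $V$ of $\bfk[x,y,z]$ if $V\circ f=V$.

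\begin{pro}\label{pro:dicho}
If $f\in\Tame_3(\bfk)$ is distorted, there is a frame $u$ such that $f$ preserves $\bfk[u_2,u_3]$ or $\bfk[u_3]$.
\end{pro}

\begin{proof}
Set $L(h)=\inf_\nu\dist(\nu,h\nu)$. If $\mu$ is the midpoint of $[\nu,h\nu]$, the CAT(0) inequality gives $\dist(\mu,h\mu)\leq\frac12\dist(\nu,h^2\nu)$. So $L(h)\leq L(h^2)/2$, and
\[
L(f)\leq2^{-r}\dist(o,f^{2^r}o)=O\big(2^{-r}|f^{2^r}|\big).
\]
Thus $L(f)=0$. Fix $\theta>1$ with $\theta^3<2$, a point $\nu$ with $\dist(\nu,f\nu)\leq\log\theta$, and a frame $u$ adapted to $\nu$. By Lemma~\ref{lem:lip},
\[
\nu(u_i\circ f^{\pm1})\leq\theta\alpha_i\qquad(i=1,2,3).
\]
If $\alpha_1>\theta\alpha_2$, then $f$ preserves $\bfk[u_2,u_3]$ by \eqref{eq:small}. If $\alpha_2>\theta\alpha_3$, then it preserves $\bfk[u_3]$. Otherwise $\nu(u_i\circ f)\leq\theta^3\alpha_3<2\alpha_3$ for all $i$. Then $f$ is affine in the frame $u$, and a linear change of frame makes it triangular.
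\end{proof}

\begin{lem}\label{lem:plane}
If $f\in\Tame_3(\bfk)$ is distorted and preserves $\bfk[u_2,u_3]$ for some frame $u$, then $f$ is conjugate in $\Tame_3(\bfk)$ to a triangular automorphism.
\end{lem}

\begin{proof}
After conjugation, $f=(ax+P(y,z),h(y,z))$ with $h\in\Aut(\A^2_\bfk)$. Every automorphism of the plane is tame \cite{vdK}. Moreover, it is either conjugate to a triangular one or has exponential degree growth \cite{FM}. Lemma~\ref{lem:nec} excludes the second possibility for $h$.
\end{proof}

\section{A horosphere and a tree}\label{par:horo}

It remains to study the group $G_z$ of tame automorphisms that preserve $\bfk[z]$. It contains maps, such as the conjugates of \eqref{eq:g}, for which Lemma~\ref{lem:nec} gives no information.

Shestakov and Umirbaev \cite{SU} proved that a tame automorphism of $\bfk[x,y,z]$ that fixes $z$ is tame as an automorphism in two variables over $\bfk[z]$. Since $\bfk[z]$ is Euclidean, this has the following consequence.

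\begin{thm}[Shestakov and Umirbaev]\label{thm:SU}
The group $G_z$ is generated by the triangular automorphisms and the involution $\sigma=(y,x,z)$.
\end{thm}

\subsection{The tree}\label{par:tree}

A {\bf $z$-frame} is a frame with $u_3=z$. To each $z$-frame we associate an algebra and a vector space,
\[
A_u=\bfk[u_2,z],\qquad W_u=\bfk u_1+\bfk u_2+\bfk[z].
\]
Let $\T$ be the simple bipartite graph whose vertices are these algebras and these spaces, with $A_u$ adjacent to $W_u$ for every $z$-frame $u$. The group $G_z$ acts on $\T$ by $hV=V\circ h^{-1}$. This action preserves the two types of vertices and is transitive on edges. We set $W_0=\bfk x+\bfk y+\bfk[z]$.

\begin{lem}
The graph $\T$ is a tree.
\end{lem}

\begin{proof}
Triangular maps fix the vertex $\bfk[y,z]$, and $\sigma$ fixes its neighbour $W_0$. So $\T$ is connected, by Theorem~\ref{thm:SU}.

Consider a path $A_0,V_1,A_1,\dots,V_r,A_r$ without backtracking, where the $A_i$ are algebras and $r\geq2$. Write $A_i=\bfk[v_i,z]$. The generator $v_i$ is unique up to $v_i\mapsto av_i+P(z)$ with $a\in\bfk^\times$. Since $A_{i-1}\neq A_i$, the classes of $v_{i-1}$ and $v_i$ form a basis of $V_i/\bfk[z]$. In particular, $(v_{i-1},v_i,z)$ is a frame.

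Each of $v_{i-1}$ and $v_{i+1}$ generates $\bfk[x,y,z]$ over $A_i$. Hence
\[
v_{i+1}=av_{i-1}+P(v_i,z),\qquad a\in\bfk^\times,
\]
and $P\notin\bfk v_i+\bfk[z]$ because $V_{i+1}\neq V_i$.

Give the monomial $v_0^jv_1^kz^l$ the degree $(j+k,l)$, and order degrees lexicographically. Then $\deg v_0=\deg v_1=(1,0)$. If $\deg v_i\geq\deg v_{i-1}\geq(1,0)$, the condition on $P$ gives $\deg P(v_i,z)>\deg v_i$, and so $\deg v_{i+1}>\deg v_i$. Therefore $\deg v_r>(1,0)$, and $A_r\neq A_0$. Thus $\T$ contains no cycle.
\end{proof}

\subsection{An invariant Busemann function}

In the apartment of the frame $(x,y,z)$, consider the ray $\xi$ given by $\log\alpha=t\,(1,1,-2)/\sqrt6$, for $t\geq0$. It starts at $o$. Along $\xi$, and along every ray with the same direction in this apartment, $\log\nu(z)$ decreases at speed $\kappa$. By Lemma~\ref{lem:lip}, all these rays are geodesic in $\X$. The Busemann function
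\[
b(\nu)=\lim_{t\to\infty}\big(\dist(\nu,\xi(t))-t\big)
\]
is convex and $1$-Lipschitz.

\begin{lem}\label{lem:bus}
The function $b$ is $G_z$-invariant. It satisfies $\kappa\, b(\nu)\geq\log\nu(z)$ on $\X$, with equality on the apartment of every $z$-frame.
\end{lem}

\begin{proof}
The involution $\sigma$ fixes $\xi$ pointwise, so it preserves $b$. Let $h$ be triangular, and let $d$ bound the degrees of $h$ and $h^{-1}$. Then $h$ fixes every point of the standard apartment with $\alpha_1\geq d\alpha_2\geq d^2\alpha_3$. This region contains a ray $\xi'$ with the same direction as $\xi$, and $h$ preserves the Busemann function of $\xi'$. In a complete CAT(0) space, the Busemann functions of two asymptotic rays differ by a constant \cite[II.8.20]{BH}. So $h$ preserves $b$, and the invariance follows from Theorem~\ref{thm:SU}.

Lemma~\ref{lem:lip} gives $\kappa\,\dist(\nu,\xi(t))\geq\log\nu(z)+\kappa t$, which proves the inequality. On the standard apartment, $\dist$ is at most the Euclidean distance. So $b$ is at most the Euclidean Busemann function of $\xi$, which is $\kappa^{-1}\log\nu(z)$. This proves the equality on that apartment. The apartments of the other $z$-frames are its images under elements of $G_z$ that fix $z$.
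\end{proof}

For every $h\in\Tame_3(\bfk)$ we have $(ho)(z)=\deg(z\circ h)\geq1$. Hence
\begin{equation}\label{eq:avoid}
b(ho)\geq0\qquad\text{for all }h\in\Tame_3(\bfk).
\end{equation}

\subsection{Paths on a horosphere}

Fix $t_0>0$ such that $\epsilon:=e^{-\kappa t_0}\leq1/4$, and set
\[
\Sigma=\{\nu\in\X\,;\ b(\nu)=-t_0\},\qquad\Sigma_0=\{\nu\in\Sigma\,;\ \alpha_1(\nu)=\alpha_2(\nu)\}.
\]

\begin{lem}\label{lem:balanced}
If $\nu\in\Sigma$ and $\alpha_1(\nu)\leq4\alpha_2(\nu)$, then $\nu$ has an adapted $z$-frame and $\alpha_3(\nu)=\epsilon$.
\end{lem}

\begin{proof}
Let $u$ be adapted to $\nu$. By Lemma~\ref{lem:bus}, $\alpha_3\leq\nu(z)\leq\epsilon$. So $1=\alpha_1\alpha_2\alpha_3\leq4\epsilon\alpha_2^2\leq\alpha_2^2$, and $\nu(z)<\alpha_2$. By \eqref{eq:small}, $z$ is a polynomial in $u_3$, necessarily of degree $1$. We can thus replace $u_3$ by $z$ without changing $\nu$. The equality case of Lemma~\ref{lem:bus} then gives $\alpha_3=\epsilon$.
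\end{proof}

Let $\nu\in\Sigma_0$, and let $u$ be an adapted $z$-frame. The weights of $\nu$ are $(\epsilon^{-1/2},\epsilon^{-1/2},\epsilon)$. The only monomials of weight less than $\epsilon^{-1/2}+\epsilon$ are $u_1$, $u_2$ and the powers of $z$. Therefore
\begin{equation}\label{eq:W}
W(\nu):=\bfk[z]+\{P\,;\ \nu(P)<\epsilon^{-1/2}+\epsilon\}
\end{equation}
is the vertex $W_u$. This defines a $G_z$-equivariant map $W\colon\Sigma_0\to\T$.

Fix $\eta>0$ with $e^{2\eta}<1+\epsilon^{3/2}$.

\begin{lem}\label{lem:near}
If $\nu\in\Sigma_0$, $\nu'\in\Sigma$ and $\dist(\nu,\nu')\leq\eta$, then $\nu'$ has an adapted $z$-frame $v$, and $W_v=W(\nu)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:lip}, $\alpha_1(\nu')/\alpha_2(\nu')\leq e^{2\eta}<4$. So Lemma~\ref{lem:balanced} provides $v$. For $i=1,2$,
\[
\nu(v_i)\leq e^\eta\nu'(v_i)\leq e^\eta\alpha_1(\nu')\leq e^{2\eta}\epsilon^{-1/2}<\epsilon^{-1/2}+\epsilon.
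\]
By \eqref{eq:W}, $W_v\subset W(\nu)$. Both spaces have dimension $2$ modulo $\bfk[z]$, so they are equal.
\end{proof}

\begin{pro}\label{pro:path}
Let $\gamma\colon[0,L]\to\Sigma$ be a $1$-Lipschitz path with endpoints in $\Sigma_0$. Then
\[
\dist_\T\big(W(\gamma(0)),W(\gamma(L))\big)\leq2L/\eta.
\]
\end{pro}

\begin{proof}
On the open set $\{\alpha_1>\alpha_2\}\subset\X$, let $A(\nu)$ be the algebra generated by the polynomials $P$ with $\nu(P)<\alpha_1(\nu)$. It is equal to $\bfk[u_2,u_3]$ in any adapted frame. This algebra is locally constant. Indeed, if $\nu'$ is close to $\nu$ and $u'$ is adapted to $\nu'$, Lemma~\ref{lem:lip} gives $\nu'(u_i)<\alpha_1(\nu')$ and $\nu(u_i')<\alpha_1(\nu)$ for $i=2,3$.

The set $I=\gamma^{-1}(\Sigma_0)$ is closed. Call a component $(s,s')$ of $[0,L]\smallsetminus I$ a {\bf gap}. Along a gap, $A(\gamma(t))$ is a constant algebra $A$. Applying Lemma~\ref{lem:near} near $s$ and near $s'$, we see that $A$ is a vertex of $\T$ adjacent to both $W(\gamma(s))$ and $W(\gamma(s'))$. These two vertices are therefore at distance at most $2$.

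Lemma~\ref{lem:near} also shows that $W\circ\gamma$ takes the same value at any two points of $I$ at distance at most $\eta$. So $W\circ\gamma$ can change only across gaps of length greater than $\eta$, and there are at most $L/\eta$ such gaps.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

The next proposition says that distances in $\T$ bound word lengths from below, even for words whose letters do not act on $\T$.

\begin{pro}\label{pro:retract}
For every finite symmetric set $S\subset\Tame_3(\bfk)$, there is a constant $C_S$ such that
\[
\dist_\T(W_0,hW_0)\leq C_S\,|h|\qquad\text{for all }h\in G_z\cap\langle S\rangle.
\]
\end{pro}

\begin{proof}
Set $D_S=\max_{s\in S}\dist(o,so)$, and choose $t_0>D_S$ in the previous paragraph. The horoball $B=\{b\leq-t_0\}$ is closed, convex and $G_z$-invariant. So the nearest point projection $\pi\colon\X\to B$ is $1$-Lipschitz \cite[II.2.4]{BH} and commutes with $G_z$. It maps $\X\smallsetminus B$ into $\Sigma$. Since $b$ is $1$-Lipschitz, we have $\pi(o)=\xi(t_0)$. This point lies in $\Sigma_0$, and $W(\pi(o))=W_0$.

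Write $h=s_1\circ\cdots\circ s_m$, with $s_j\in S$ and $m=|h|$. Join the successive points $s_1\cdots s_jo$ by geodesic segments. This gives a path from $o$ to $ho$ of length at most $D_Sm$. By \eqref{eq:avoid}, $b\geq-D_S$ along this path, so the path avoids $B$. Its image under $\pi$ is a path in $\Sigma$ from $\pi(o)$ to $h\pi(o)$, of length at most $D_Sm$. Proposition~\ref{pro:path} gives the result with $C_S=2D_S/\eta$.
\end{proof}

We can now conclude. The two conditions of Theorem~\ref{main} are sufficient by Theorem~\ref{rates}.

Conversely, let $f$ be distorted. Its Jacobian is a root of unity by Lemma~\ref{lem:nec}. By Lemma~\ref{lem:plane}, it suffices to find a frame $u$ such that $f$ preserves $\bfk[u_2,u_3]$. By Proposition~\ref{pro:dicho}, we may assume after conjugation that $f\in G_z$.

Proposition~\ref{pro:retract} gives $\dist_\T(W_0,f^NW_0)=o(N)$. Since $f$ acts on the tree $\T$ without inversion, it fixes a vertex. If this vertex is an algebra, we are done. If it is a space $W$, then $f$ acts linearly on the plane $W/\bfk[z]$. Choose a $z$-frame $u$ with $W_u=W$ such that the class of $u_2$ is an eigenvector. Then $f$ preserves $\bfk[u_2,z]$. \qed

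\section{Appendix: two examples in larger groups}

\subsection{A distorted automorphism with unbounded degrees}\label{par:seven}

\begin{pro}
The map $g$ of \eqref{eq:g} satisfies $\deg(g^N)=N+1$. The distortion of $g\times\mathrm{id}$ in $\Tame_7(\bfk)$ is at least $m^{c\log m}$, for some $c>0$.
\end{pro}

\begin{proof}
Let $R=\bfk[\lambda,\lambda^{-1}]$ and $t=\lambda+\lambda^{-1}$. The ring $R$ is free over $\bfk[t]$ with basis $(1,\lambda)$, and
\[
\lambda(a+b\lambda)=-b+(a+tb)\lambda.
\]
So $g$ is multiplication by $\lambda$. The largest degree in $t$ of an entry of the matrix of $\lambda^N$ is $N$, which gives the first assertion.

Restriction of scalars gives a homomorphism
\[
\Aut(\A^3_R)\to\Aut(\A^6_{\bfk[t]})\subset\Aut(\A^7_\bfk).
\]
It sends $\Delta(\lambda)$ and the generators of Section~\ref{par:lower} to tame automorphisms. Let $\iota$ be the tame involution $(a,b)\mapsto(a+tb,-b)$ of the first copy of $R$. It exchanges $\lambda$ and $\lambda^{-1}$ on that copy. Then $\iota\circ\Delta(\lambda)^{-N}\circ\iota$ multiplies the three copies of $R$ by $(\lambda^N,\lambda^N,1)$. Hence
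\[
g^{2N}\times\mathrm{id}=\iota\circ\Delta(\lambda)^{-N}\circ\iota\circ\Delta(\lambda)^N,
\]
and Proposition~\ref{pro:diag0} applies.
\end{proof}

\subsection{A Jonqui\`eres twist and Valiant's problem}\label{par:VP}

The plane transformation $f(x,y)=(2x,(y+1)/x)$ has linear degree growth, so it is undistorted in $\Cr_2$ by \cite{CC}. Consider the polynomials
\[
I_r=\sum_{J\subset\{0,\dots,r-1\}}\ \prod_{i,j\in J,\ i\leq j}q_{ij}
=\sum_{\varepsilon\in\{0,1\}^r}\ \prod_{i\leq j}\big(1+\varepsilon_i\varepsilon_j(q_{ij}-1)\big).
\]
Let $h(r)$ be the least depth of a formula for $I_r$ with inputs $1$ and the variables $q_{ij}$. The second expression shows that $(I_r)$ belongs to the constant-free class $\mathrm{VNP}^0$. Families in $\mathrm{VP}^0$ have formulas of depth $O((\log r)^2)$, by \cite{Hy}.

\begin{pro}
If $f\times\mathrm{id}$ is undistorted in $\Cr_3(\Q)$, then $h(r)\geq r/4-O(\log r)$. In particular, $\mathrm{VP}^0\neq\mathrm{VNP}^0$.
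\end{pro}

\begin{proof}
Set $\mu=(2x,y/x,z)$. By induction on $N$,
\[
f^N\times\mathrm{id}=\mu^N\circ e_y(\Theta_N),\qquad\Theta_N=\sum_{l<N}2^{\binom l2}x^l.
\]
Take $N=2^r$ and expand $l$ in base $2$. This shows that $\Theta_N$ is the value of $I_r$ at
\[
q_{ii}=2^{\binom{2^i}{2}}x^{2^i},\qquad q_{ij}=2^{2^{i+j}}\quad(i<j).
\]
Add to the set $S$ of Section~\ref{par:lower} generators of the monomial group $\GL_3(\Z)\ltimes(2^\Z)^3$. In this group, multiplying a coordinate by $2^M$, or by the $M$-th power of another coordinate, has length $O(1+\log M)$ (see \cite{LMR}). So $|\mu^N|=O(r)$.

The shear $e_z(q_{ij})$ is the conjugate of $e_z(1)$ by $z\mapsto q_{ij}z$, so we also have $\ell(q_{ij})=O(r)$. Lemma~\ref{lem:formula} now gives
\[
|f^{2^r}\times\mathrm{id}|=O\big(r\,16^{h(r)}\big).
\]
If $f\times\mathrm{id}$ is undistorted, the left-hand side is at least $c\,2^r$ for some $c>0$.
\end{proof}

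\begin{thebibliography}{99}

\bibitem{AFMSV} Y. Alekseev, Y. Filmus, I. Mertz, A. Smal and A. Vinciguerra, \emph{Catalytic computing and register programs beyond log-depth}, arXiv:2504.17412.

\bibitem{BC} M. Ben-Or and R. Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. 21 (1992).

\bibitem{BF} J. Blanc and J.-P. Furter, \emph{Length in the Cremona group}, Ann. H. Lebesgue 2 (2019).

\bibitem{Bo} A. Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BCKLS} H. Buhrman, R. Cleve, M. Kouck\'y, B. Loff and F. Speelman, \emph{Computing with a full memory: catalytic space}, Proceedings of STOC 2014.

\bibitem{CC} S. Cantat and Y. de Cornulier, \emph{Distortion in Cremona groups}, arXiv:1806.01674.

\bibitem{FM} S. Friedland and J. Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems 9 (1989).

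\bibitem{Hy} L. Hyafil, \emph{On the parallel evaluation of multivariate polynomials}, SIAM J. Comput. 8 (1979).

\bibitem{vdK} W. van der Kulk, \emph{On polynomial rings in two variables}, Nieuw Arch. Wiskunde (3) 1 (1953).

\bibitem{LP1} S. Lamy and P. Przytycki, \emph{Acylindrical hyperbolicity of the three-dimensional tame automorphism group}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem{LP2} S. Lamy and P. Przytycki, \emph{Presqu'un immeuble pour le groupe des automorphismes mod\'er\'es}, Ann. H. Lebesgue 4 (2021).

\bibitem{LP3} S. Lamy and P. Przytycki, \emph{Tits alternative for the 3-dimensional tame automorphism group}, preprint, 2022.

\bibitem{LU} A. Lonjou and C. Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. 170 (2021).

\bibitem{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).

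\bibitem{SU} I. Shestakov and U. Umirbaev, \emph{The tame and the wild automorphisms of polynomial rings in three variables}, J. Amer. Math. Soc. 17 (2004).

\bibitem{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\bibitem{Vi} A. Vinciguerra, \emph{An operator approach to register programs for catalytic computing}, arXiv:2609.18692.

\end{thebibliography}

\end{document}
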